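# Self-similar shrinkers and Type I blow-up for the Landau–Lifshitz–Gilbert equation in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimensions in which the Landau–Lifshitz–Gilbert equation (LLG) has backward self-similar solutions of moderate growth, allowing the spins to rotate about a fixed axis as the solution contracts. In dimensions one and two, only constants occur. In every dimension $N\ge3$ and for every damping $0<\alpha<1$ there are infinitely many such solutions, each singular at a single point. Their profiles consist of two twisted tubes of harmonic maps of opposite degrees, held apart by the precession.

As a consequence, we obtain smooth solutions of finite energy, initially constant outside a ball, that blow up at one point at exactly the self-similar rate.

## 1. Introduction

### 1.1. The Landau–Lifshitz–Gilbert equation: singularities and shrinkers

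The magnetization $m:\mathbb R^N\times I\to\mathbb S^2$ of an isotropic ferromagnet evolves according to
$$\partial_t m=\beta\, m\times\Delta m-\alpha\, m\times(m\times\Delta m),\qquad \alpha\in[0,1],\quad\beta=\sqrt{1-\alpha^2}.\tag{LLG}$$
The first term describes precession and the second describes damping. The endpoints $\alpha=1$ and $\alpha=0$ give the harmonic map heat flow and the Schrödinger map equation.

The equation commutes with parabolic dilations and with rotations of $\mathbb S^2$. Let $\mathcal R_\vartheta$ be the rotation of angle $\vartheta$ about $e_3$. By a *shrinker* we mean a solution of the form
$$m(x,t)=\mathcal R_{-a\log(T-t)}\,f\Big(\frac{x}{\sqrt{T-t}}\Big),\qquad t<T,\quad a\in\mathbb R.\tag{1.1}$$
Equivalently, the profile $f:\mathbb R^N\to\mathbb S^2$ satisfies
$$\Delta f+|\nabla f|^2f=\alpha X-\beta f\times X,\qquad X=\tfrac12\,y\cdot\nabla f+a\,e_3\times f.\tag{1.2}$$
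The angular velocity $a$ is an unknown of the problem. It plays the same role in the complex Ginzburg–Landau equation [19], and rotated self-similar solutions are also studied for the Navier–Stokes equations [18].

A singularity at time $T$ is of *Type I* if $\sqrt{T-t}\,\|\nabla m(t)\|_\infty$ stays bounded, and of *Type II* otherwise. Shrinkers are the models for the first kind.

For $0<\alpha<1$, Ding and Wang [8] proved that smooth solutions can break down in dimensions three and four. Their argument is by contradiction and gives neither a rate nor a profile. In the plane, Xu and Zhao [21] and Wei, Zhang and Zhou [20] constructed singularities by concentrating a harmonic map, and these are of Type II. Forward self-similar solutions exist in all dimensions [12].

Shrinkers were first studied in this range of $\alpha$ by Gutiérrez and de Laire [13], who classified them for $N=1$ and $a=0$. Every nonconstant profile then satisfies $|f'(y)|=ce^{\alpha y^2/4}$. The corresponding solutions have infinite energy, and their gradient diverges at every point as $t\to T$.

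### 1.2. Aims and statements of the main results

The work [13] leads to the following question. *Does (LLG) have shrinkers that describe a localized singularity, and do they arise from smooth data of finite energy?* We answer both parts for all $N$ and all $0<\alpha<1$.

In low dimensions the growth found in [13] is unavoidable.

**Theorem 1.1.** *Let $N\le2$, $0<\alpha\le1$ and $a\in\mathbb R$. If $f$ is a smooth solution of (1.2) and $\int|\nabla f|^2e^{-c|y|^2}dy<\infty$ for some $c<\alpha/2$, then $f$ is constant.*

The profiles of [13] show that $\alpha/2$ cannot be increased. From the physical dimension $N=3$ onwards the answer is different. Write $y=(re^{i\theta},y')\in\mathbb C\times\mathbb R^{N-2}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$, and set
$$\Sigma=\{y:\ r^2=2/\alpha,\ |y'|^2=2(N-3)/\alpha\}.$$
For $N=3$ this is a circle.

**Theorem 1.2.** *Let $N\ge3$ and $0<\alpha<1$. For every sufficiently large integer $l$ there are $a_l\in\mathbb R$ and a nonconstant smooth solution $f_l$ of (1.2), with $a=a_l$, having the following properties.*

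*(i) $f_l(re^{i\theta},y')=\mathcal R_{l\theta}f_l(r,y')$, and $|\nabla^kf_l(y)|\le C_{k,l}\langle y\rangle^{-k}$ for all $k\ge1$.*

*(ii) The shrinker (1.1) converges in $C^\infty_{\rm loc}(\mathbb R^N\setminus\{0\})$ as $t\to T^-$.*

*(iii) As $l\to\infty$,*
$$a_l\to-\frac{\beta}{2\alpha},\qquad \tfrac12|\nabla f_l|^2\,dy\rightharpoonup8\pi\,\mathcal H^{N-2}|_\Sigma\quad\text{as Radon measures}.$$

In particular these solutions do rotate. By (i), the rotation can also be viewed as a rigid motion of space. The solutions are exactly invariant under the parabolic dilation of ratio $e^{\pi/|a_l|}$. Our last result shows that each of them is the profile of a singularity of the Cauchy problem.

**Theorem 1.3.** *Let $N\ge3$ and $0<\alpha<1$, and let $f=f_l$ and $a=a_l$ be as in Theorem 1.2. There is a smooth solution $m$ of (LLG) on $\mathbb R^N\times[0,1)$ such that:*

*(i) $m(\cdot,0)=e_3$ outside a ball, and $\|\nabla m(t)\|_{L^2}\le\|\nabla m(0)\|_{L^2}$ for all $t$;*

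*(ii) as $t\to1^-$,*
$$\mathcal R_{a\log(1-t)}\,m(\sqrt{1-t}\;\cdot,t)\to f\ \text{ in }C^1_{\rm loc}(\mathbb R^N),\qquad\sqrt{1-t}\,\|\nabla m(t)\|_\infty\to\|\nabla f\|_\infty>0;$$

*(iii) $\nabla m$ is bounded on $\{|x|\ge\rho\}\times[0,1)$ for every $\rho>0$.*

This behavior is stable up to finitely many conditions, with no symmetry imposed on the perturbation (Remark 4.2). To our knowledge, these are the first Type I singularities of finite energy for (LLG) with $0<\alpha<1$.

Let us describe the mechanism informally. In a plane transverse to $\Sigma$, the twist $e^{il\theta}$ acts as a strong easy-axis anisotropy, which crushes an isolated harmonic map. A neighboring harmonic map of opposite degree makes it swell, and the two effects cancel at a definite distance. The damping part of the drift in (1.2) balances the curvature of $\Sigma$. The precession part pushes the two harmonic maps in opposite directions, and their mutual attraction compensates for this when they have a definite size. The resulting tubes have thickness of order $l^{-3/2}(\log l)^{-3/4}$ and separation of order $l^{-1}(\log l)^{-1/2}$.

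Several ingredients have precedents. Traveling pairs of opposite degree were found numerically in planar ferromagnets by Cooper [5], and constructed for the easy-plane model by Lin and Wei [16]. Bessel tails for small skyrmions appear in [2]. The factorization of the linearized operator is standard [11], and the inner–outer splitting is the one used in [6, 7]. The passage from a profile to finite-energy data follows the strategy of [3, 4].

### 1.3. Comparison with the endpoint cases $\alpha=0$ and $\alpha=1$

For $\alpha=1$ and $a=0$, equation (1.2) is variational, and its solutions of finite Gaussian energy are the quasi-harmonic spheres of Lin and Wang [15]. The examples of Fan [9] and Gastel [10], and the stable profiles of [1, 3], come from a scalar ODE. They take values in spheres of dimension at least three, so they do not provide a starting point for (LLG). For the heat flow from three-dimensional domains into $\mathbb S^2$, Dávila, del Pino, Pesce and Wei [6] constructed Type II blow-up along a circle. For $\alpha=0$, Type II blow-up in the plane is described in [14, 17].

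Our profiles are not perturbations of solutions at either endpoint. The thickness of the tubes is proportional to $\sqrt\beta$, and our balancing conditions degenerate when $\beta=0$. When $\alpha\to0$, the set $\Sigma$ escapes to infinity. Theorems 1.2 and 1.3 make no assertion about these two cases.

**Structure of the paper.** Section 2 contains the proof of Theorem 1.1. In Section 3 we construct the profiles and prove Theorem 1.2. Theorem 1.3 is proved in Section 4.

## 2. Rigidity in low dimensions. Theorem 1.1

Put $e=\frac12|\nabla f|^2$. Equation (1.2) gives $X\cdot\Delta f=\alpha|X|^2$, and hence
$$\sum_k\partial_k(X\cdot\partial_kf)=\alpha|X|^2+e+\tfrac12y\cdot\nabla e.$$
Increase $c$ slightly, keeping $0<c<\alpha/2$, and integrate against $G=e^{-c|y|^2}$. Since $|X|\le|y||\nabla f|+|a|$, a cutoff argument justifies the integrations by parts. We find
$$\alpha\int|X|^2G+\int\Big(1-\frac N2+c|y|^2\Big)eG=2c\int X\cdot(y\cdot\nabla f)\,G\le\int\big(2c|X|^2+c|y|^2e\big)G.$$
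Therefore $(\alpha-2c)\int|X|^2G\le(\frac N2-1)\int eG$, and $X\equiv0$ when $N\le2$.

It follows that $\mathcal R_{as}f(e^{s/2}y)$ does not depend on $s$. Letting $s\to-\infty$ and using $\mathcal R_{as}f(0)=f(0)$, we obtain $f(y)=f(0)$. ∎

## 3. Existence and properties of the profiles

From now on $N\ge3$ and $0<\alpha<1$ are fixed.

### 3.1. Reduction to a planar equation

We identify $\mathbb S^2$ with $\mathbb C\cup\{\infty\}$ through $w=(m_1+im_2)/(1+m_3)$. Then $e_3$ corresponds to $0$, the rotation $\mathcal R_\vartheta$ is multiplication by $e^{i\vartheta}$, and $m\times$ is multiplication by $i$. Put
$$\kappa=\alpha+i\beta,\qquad\tau(w)=\Delta w-\frac{2\bar w}{1+|w|^2}\nabla w\cdot\nabla w,$$
where the dot product is complex bilinear. Then (LLG) reads $\partial_tw=\kappa\tau(w)$, and the coordinate $W$ of a profile solves
$$\mathcal LW=\kappa\,\frac{2\bar W}{1+|W|^2}\nabla W\cdot\nabla W,\qquad\mathcal L=\kappa\Delta-\tfrac12y\cdot\nabla-ia.\tag{3.1}$$

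We perturb a map $U$ by means of the rotation $\Gamma(U):\varphi\mapsto(U+\varphi)/(1-\bar U\varphi)$. For $u=\Gamma(U)\varphi$, define
$$p_k=\frac{\partial_kU}{1+|U|^2},\quad\Omega_k=U\bar p_k-\bar Up_k,\quad D_k=\partial_k+\Omega_k,\quad q_k=D_k\varphi+p_k+\bar p_k\varphi^2 .$$
With $J=(1+|U|^2)/(1-\bar U\varphi)^2$, differentiation gives
$$\partial_ku=Jq_k,\qquad\tau(u)=J\sum_k\Big(D_kq_k+2\bar p_k\varphi q_k-\frac{2\bar\varphi}{1+|\varphi|^2}q_k^2\Big).\tag{3.2}$$

Here $\varphi$ represents a tangent vector to $\mathbb S^2$ at $U$ in an orthonormal frame, and $D$ is the covariant derivative. We call such a $\varphi$ a *section*. Near a pole of $U$ we use the chart $1/u$, in which $U$ and $\varphi$ become $1/U$ and $-\bar U\varphi/U$. The regularity of sections is always understood in these charts. Sections can equally be regarded as $\mathbb R^3$-valued fields tangent to the sphere.

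Let $z=y'$ if $N=3$ and $z=|y'|$ if $N\ge4$, and put $\xi=r+iz$. Functions of the form $e^{il\theta}u(\xi)$ will be called *equivariant*. Define
$$H(\xi)=\frac1r+i\,\frac{N-3}{z}-\frac\alpha2\,\xi,$$
the middle term being absent when $N=3$. As a planar vector field, $H$ has negative definite Jacobian. It vanishes at $\xi_*=\sqrt{2/\alpha}\,(1+i\sqrt{N-3})$, the point that corresponds to $\Sigma$.

The construction depends on eight real parameters,
$$\mathbf v=(v_1,\ v_2,\ A,\ \nu,\ \xi_0-\xi_*,\ \gamma-\arg\xi_*)\in\mathbb R^3\times\mathbb C^2\times\mathbb R,\qquad|\mathbf v|\le\delta,$$
where $\delta>0$ is small and independent of $l$. We set $\Lambda=\log l$, $R=\Lambda^2$ and
$$\begin{gathered}\varepsilon=\frac{\operatorname{Re}\xi_0}{l},\qquad a=\frac A{\varepsilon^2},\qquad\mu=(1+i\bar\kappa A)^{1/2},\\ d=\frac{e^{v_1}}{\sqrt\Lambda},\qquad\lambda=\Big(\frac\beta2|\xi_*|\,e^{v_2}\varepsilon d^3\Big)^{1/2},\qquad\lambda_\pm=\lambda e^{\pm\nu}.\end{gathered}\tag{3.3}$$

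We write $F\lesssim G$ for $F\le CG$. We write $F\preceq G$, or $F=\tilde O(G)$, for $|F|\le C\Lambda^CG$. The constants depend only on $N$ and $\alpha$, and $l$ is always large. Note that $\varepsilon\preceq\lambda^2$, that $2\log(1/\lambda)=\Lambda+O(\log\Lambda)$, and that $e^{-cR}$ is smaller than any power of $\lambda$ for each $c>0$.

Introduce the variable $\zeta$ by $\xi=\xi_0-\varepsilon e^{i\gamma}\zeta$. For $W=e^{il\theta}u$, equation (3.1) becomes
$$\mathcal E(u):=\tau(u)+\varepsilon\big(b_+\partial_\zeta u+b_-\partial_{\bar\zeta}u\big)-\mathcal V(u)=0.\tag{3.4}$$
Here $\tau$ is now taken in the $\zeta$-plane, and
$$\mathcal V(u)=\Big(V\frac{1-|u|^2}{1+|u|^2}+i\bar\kappa A\Big)u,\qquad V=\frac{(\operatorname{Re}\xi_0)^2}{r^2},$$
$$b_+=-e^{-i\gamma}\Big(H+\frac{i\beta}2\xi\Big),\qquad b_-=-e^{i\gamma}\Big(\bar H+\frac{i\beta}2\bar\xi\Big).$$
Observe that $\mathcal V$ is a smooth vector field on the whole sphere. On the disc $\mathbb D=\{|\zeta|<4R\}$ we have
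$$V=1+\tilde O(\lambda^2),\qquad b_\pm=b_\pm(\xi_0)+\tilde O(\lambda^2),\qquad\varepsilon b_\pm=\tilde O(\lambda^2).\tag{3.5}$$

### 3.2. The approximate solution

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $K_1$ the modified Bessel function, let
$$\mathcal K(\eta)=\frac{\mu|\eta|K_1(\mu|\eta|)}{\eta}.$$
This function solves $\Delta\mathcal K=\mu^2\mathcal K$ for $\eta\ne0$ and decays exponentially with its derivatives. Near the origin, $\nabla^k(\mathcal K-1/\eta)=O(|\eta|^{1-k}|\log|\eta||)$. We take
$$U=\chi(2|\zeta|/R)\big(\lambda_+\mathcal K(\eta_+)+\lambda_-\mathcal K(\eta_-)\big),\qquad\eta_+=\zeta-id,\quad\eta_-=\bar\zeta-id.\tag{3.6}$$

Put $\varrho=\min|\eta_\pm|$, $\omega=(\lambda^2+\varrho^2)^{1/2}$ and $\mathbb B_\pm=\{|\eta_\pm|<d/2\}$. The reflection $\zeta\mapsto\bar\zeta$ exchanges the indices $+$ and $-$ in (3.4)–(3.6). Every computation on $\mathbb B_+$ therefore has a counterpart on $\mathbb B_-$.

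On $\mathbb B_+$, with $\eta=\eta_+$ and $U_0=\lambda_+/\eta$,
$$U=U_0+\frac{\lambda_-}{\bar\eta-2id}+\lambda U_1,\qquad|U_1|\lesssim d|\log d|,\quad|\nabla U_1|\lesssim|\log\varrho|.\tag{3.7}$$
In particular $|U/U_0-1|\le\varrho/d$ and $|\nabla(U/U_0)|\lesssim1/d$ there. For $k\le2$ we also have
$$|\nabla^kU|\preceq\lambda\omega^{-1-k}\ \ (\varrho\ge\lambda),\qquad|\nabla^k(1/U)|\preceq\lambda^{-k}\ \ (\varrho\le2\lambda).\tag{3.8}$$
As a map into $\mathbb S^2$, $U$ is of class $C^{2,1/2}$ and depends continuously on $\mathbf v$ in $C^2(\overline{\mathbb D})$.

We use the notation $p_\zeta=\frac12(p_1-ip_2)$ and $p_{\bar\zeta}=\frac12(p_1+ip_2)$, and likewise for $D$. Let $E=\mathcal E(U)/(1+|U|^2)$.

**Lemma 3.1.** *On $\mathbb B_+$ we have $|p_{\bar\zeta}|\preceq\lambda$ and $|Up_{\bar\zeta}|\preceq\lambda^2/\omega$. On $\mathbb D$,*
$$\min(1,|U|)\preceq\frac\lambda\omega,\quad|p|\preceq\frac\lambda{\omega^2},\quad|p\cdot p|\preceq\frac{\lambda^2}{\omega^2},\quad\Big|\sum_kD_kp_k\Big|\preceq1,\quad|E|\preceq\frac{\lambda^2}{\omega^2}.$$

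*Proof.* On $\mathbb B_+$, (3.7) shows that $1+|U|^2$ is comparable to $\omega^2/\varrho^2$, and that
$$|\partial_\zeta U|\lesssim\lambda/\varrho^2,\qquad|\partial_{\bar\zeta}U|\lesssim\lambda(d^{-2}+|\log\varrho|).$$
Moreover $\varrho|\log\varrho|\preceq\omega$ and $p\cdot p=4p_\zeta p_{\bar\zeta}$. Outside $\mathbb B_\pm$ we have $|U|+|\nabla U|\preceq\lambda$ and $\omega\preceq1$. This proves all but the last two bounds. It also gives $|U||p\cdot p|\preceq\lambda^3/\omega^3$.

For $|\zeta|<R/2$, the equation $\Delta U=\mu^2U$ yields
$$\sum_kD_kp_k=\frac{\mu^2U}{1+|U|^2}-2\bar U\,p\cdot p,$$
$$E=\frac{2V|U|^2U}{(1+|U|^2)^2}-2\bar U\,p\cdot p+\frac{(1-V)U}{1+|U|^2}+\varepsilon(b_+p_\zeta+b_-p_{\bar\zeta}).$$
The last two bounds follow from (3.5). For $|\zeta|\ge R/2$ both quantities are $O(e^{-R/4})$. ∎

By (3.2), for $u=\Gamma(U)\varphi$ we can write
$$J^{-1}\mathcal E(u)=E+L\varphi+\mathcal N(\varphi),$$
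where $L$ is the real-linear operator
$$L\varphi=\sum_kD_kD_k\varphi+2|p|^2\varphi-2(p\cdot p)\bar\varphi+\varepsilon(b_+D_\zeta+b_-D_{\bar\zeta})\varphi-\mathcal V_1\varphi.\tag{3.9}$$
Here $\mathcal V_1$ is the derivative at $\varphi=0$ of $J^{-1}\mathcal V(u)$, the pullback of $\mathcal V$ by a rotation. The derivatives of this pullback are bounded uniformly in the rotation, and $\Gamma(0)$ is the identity. Thus
$$\mathcal V_1=\mu^2+\tilde O(\lambda/\omega).$$
For $|\varphi|\le1$, (3.2) and Lemma 3.1 give, on $\mathbb D$,
$$\omega^2|\mathcal N(\varphi)|\preceq(|\varphi|+\omega|D\varphi|)^2.\tag{3.10}$$
In the region $|\zeta|\ge R$ we have $U=0$. There, with $W=e^{il\theta}\varphi$,
$$e^{il\theta}L\varphi=\varepsilon^2\bar\kappa\,\mathcal LW,\qquad e^{il\theta}\mathcal N(\varphi)=-\varepsilon^2\frac{2\bar W}{1+|W|^2}\nabla_yW\cdot\nabla_yW.\tag{3.11}$$

### 3.3. Linear estimates

For $j=1,2$, let $Y_j^\pm$ be equal to $\eta_\pm^{-j}$ on the annulus $|\lambda_\pm|<|\eta_\pm|<2|\lambda_\pm|$, and to zero elsewhere. We impose the conditions
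$$\int\varphi\,\overline{Y_j^\pm}=0,\qquad j=1,2.\tag{3.12}$$
On $\mathbb B_\pm$ write $\eta_\pm=\varrho e^{i\vartheta}$ and $\sigma=|\lambda_\pm|^2/(|\lambda_\pm|^2+\varrho^2)$. The covariant derivative associated with $\lambda_\pm/\eta_\pm$ is $D^0=\nabla+2i\sigma\nabla\vartheta$. Define
$$\mathcal Q_\pm(\varphi)=\int_{\mathbb B_\pm}\Big(|D^0\varphi|^2-\frac{4\sigma(1-\sigma)}{\varrho^2}|\varphi|^2\Big).$$

**Lemma 3.2.** *If an $H^1$ section $\varphi$ satisfies (3.12), then $\mathcal Q_\pm(\varphi)\ge0$ and*
$$\int_{\mathbb B_\pm}\Big(|D^0\varphi|^2+\frac{|\varphi|^2}{\omega^2}\Big)\preceq\mathcal Q_\pm(\varphi)+\int_{\mathbb B_\pm}|\varphi|^2.$$

*Proof.* Rescale so that $\sigma=(1+\varrho^2)^{-1}$. The disc then has a large radius $S$, with $\log S\lesssim\Lambda$. The Fourier mode $h(\varrho)e^{in\vartheta}$ contributes $2\pi$ times
$$Q_n(h)=\int_0^S\Big(|h'|^2+\frac{(n+2\sigma)^2-4\sigma(1-\sigma)}{\varrho^2}|h|^2\Big)\varrho\,d\varrho .$$
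We compare this with $M(h)=\int_0^S|h|^2(1+\varrho^2)^{-2}\varrho\,d\varrho$.

For $n\ge1$ and for $n\le-3$, the numerator of the potential is at least $1$. Hence $Q_n\ge M$.

For the three remaining modes, the identity $\varrho\sigma'=-2\sigma(1-\sigma)$ gives
$$Q_n(h)=\int_0^S\Big|h'-\frac{n+2\sigma}\varrho h\Big|^2\varrho\,d\varrho+(n+2\sigma(S))|h(S)|^2.\tag{3.13}$$
The boundary term at the origin vanishes along a sequence. For $n=0,-1$ this is because $\int_0^1|h|^2d\varrho/\varrho<\infty$. For $n=-2$ it is because $n+2\sigma=O(\varrho^2)$ and $|h|^2\lesssim1+|\log\varrho|$.

Let $n\in\{-1,-2\}$. We claim that $Q_n\ge cM$ for large $S$, under the condition $\int_1^2h\varrho^{n+1}d\varrho=0$ given by (3.12). Otherwise there are $S_k\to\infty$ and $h_k$ with $M(h_k)=1$ and $\limsup Q_n(h_k)\le0$. The integrals
$$\int_0^{S_k}\big(|h_k'|^2+(n+2\sigma)^2\varrho^{-2}|h_k|^2\big)\varrho\,d\varrho$$
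are then bounded, which prevents loss of mass in $M$ at $0$ and at $\infty$. A weak limit $h$ on $(0,\infty)$ has $M(h)=1$ and $Q_n(h)\le0$. Since $\int_1^\infty|h|^2d\varrho/\varrho<\infty$, formula (3.13) holds for $h$ without boundary term. So $h$ is a multiple of $\varrho^n(1-\sigma)$, which contradicts the orthogonality condition.

For $n=0$, write $h=(1-\sigma)g$. Then (3.13) gives $Q_0(h)\ge\int(1-\sigma)^2|g'|^2\varrho\,d\varrho$. We also have
$$(1-\sigma(\varrho))^2\int_\varrho^S\frac{dt}{t(1-\sigma(t))^2}\lesssim\Lambda.$$
Compare $g(\varrho)$ with $g(\varrho')$ by the Cauchy–Schwarz inequality, and average over $S/2<\varrho'<S$. This gives
$$M(h)\lesssim\sup|h|^2\lesssim\Lambda Q_0(h)+S^{-2}\int_0^S|h|^2\varrho\,d\varrho.$$

Summing over the modes and returning to the original scale, we obtain $\mathcal Q_\pm\ge0$ and the bound for $D^0\varphi$. The bound for $\varphi/\omega$ follows from $|\nabla|\varphi||\le|D^0\varphi|$ and
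$$\int_{\mathbb B_\pm}\frac{g^2}{\omega^2}\lesssim\Lambda^2\int_{\mathbb B_\pm}|\nabla g|^2+\frac\Lambda{d^2}\int_{\mathbb B_\pm}g^2,$$
which is proved by the same comparison along each ray. ∎

Let $\varpi=\exp\big(\frac14(|\zeta|-R)_+\big)$, and define
$$\|\varphi\|_{\rm in}=\sup_{\mathbb D}\varpi\,(|\varphi|+\omega|D\varphi|),\qquad\|h\|_*=\sup_{\mathbb D}\varpi\,\omega^2|h|.$$

**Proposition 3.3.** *For every bounded section $h$ there are a unique $\varphi\in H^1_0(\mathbb D)$ satisfying (3.12) and unique $c_j^\pm\in\mathbb C$ such that*
$$L\varphi=h+\sum c_j^\pm Y_j^\pm.$$
*Moreover $\varphi\in W^{2,q}(\mathbb D)$ for all $q<\infty$, and $\|\varphi\|_{\rm in}\preceq\|h\|_*$.*

*Proof.* Put $I=\int_{\mathbb D}(|D\varphi|^2+|\varphi|^2/\omega^2)$. We have $\Omega=-2i|U|^2(1+|U|^2)^{-1}\nabla\arg U$. By (3.7), on $\mathbb B_\pm$,
$$D-D^0=\tilde O(\lambda/\omega),\qquad2|p|^2=\frac{4\sigma(1-\sigma)}{\varrho^2}+\tilde O(\lambda/\omega^2).$$
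Outside these discs $|p|\preceq\lambda$. Using (3.9), (3.5) and Lemma 3.1, we get
$$-\operatorname{Re}\int\bar\varphi L\varphi\ge\mathcal Q_+(\varphi)+\mathcal Q_-(\varphi)+\int_{\mathbb D\setminus(\mathbb B_+\cup\mathbb B_-)}|D\varphi|^2+\frac12\int_{\mathbb D}|\varphi|^2-\tilde O(\lambda)\,I.$$
Under (3.12), Lemma 3.2 therefore gives $I\preceq-\operatorname{Re}\int\bar\varphi L\varphi$. The Lax–Milgram theorem, applied on the subspace of $H_0^1$ defined by (3.12), provides $\varphi$ and $c_j^\pm$. It also gives
$$I^{1/2}\preceq\|\omega h\|_{L^2}\preceq\|h\|_*.$$
Testing the equation with $e^{-ij\vartheta}$ times a radial bump function supported in the annulus, we find $\|c_j^\pm Y_j^\pm\|_*\preceq\|h\|_*$.

Now rescale a ball of radius $\Lambda^{-C}\omega$ to unit size. By (3.8), in one of the two charts $L$ becomes the Laplacian plus lower-order terms with bounded coefficients. The interior and boundary $W^{2,q}$ estimates give
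$$|\varphi|+\omega|D\varphi|\preceq I^{1/2}+\|h\|_*\preceq\|h\|_*.$$

It remains to insert the weight. For $R<|\zeta|<4R$, the drift in $L$ is small and $\operatorname{Re}\mathcal V_1\ge3/4$. Hence
$$\Delta|\varphi|^2\ge|\varphi|^2-C|h|^2 .$$
Since $\Delta\varpi^{-2}\le\frac14\varpi^{-2}$ there, the maximum principle yields $|\varphi|^2\preceq\|h\|_*^2\,\varpi^{-2}$. The local estimates give the same decay for the gradient. ∎

For the exterior region we use the semigroup of $\mathcal L$,
$$S(s)h(y)=e^{-ias}\big(e^{\kappa(1-e^{-s})\Delta}h\big)(e^{-s/2}y),\tag{3.14}$$
and the norm $\|W\|_{\rm out}=\sup_{\mathbb R^N}(|W|+\langle y\rangle|\nabla W|)$.

**Lemma 3.4.** *Let $h$ be equivariant with $|h|\le\langle y\rangle^{-2}$. Then $W=-\int_0^\infty S(s)h\,ds$ is an equivariant solution of $\mathcal LW=h$, and $\|W\|_{\rm out}\lesssim1$ uniformly in $l$ and $a$.*

*Proof.* The kernel of $e^{\kappa t\Delta}$ has modulus $(4\pi t)^{-N/2}e^{-\alpha|x|^2/4t}$. For $0<t\le1$ we thus have
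$$|e^{\kappa t\Delta}h|+\sqrt t\,|\nabla e^{\kappa t\Delta}h|\lesssim\langle x\rangle^{-2}.$$
Equivariance gives $e^{\kappa t\Delta}h(0)=0$. With $\rho=e^{-s/2}$, it follows that
$$|\nabla W|\lesssim\int_0^1\frac{\langle\rho y\rangle^{-2}}{\sqrt{1-\rho^2}}\,d\rho\lesssim\langle y\rangle^{-1},\qquad|W|\lesssim1+\int_0^{1/2}\min\big(\rho|y|,\langle\rho y\rangle^{-2}\big)\frac{d\rho}\rho\lesssim1.$$
The equation holds because $S(s)h\to0$ locally uniformly as $s\to\infty$. ∎

### 3.4. The balancing conditions

For $j=1,2$ define
$$Z_j^\pm=\frac{\chi(4|\eta_\pm|/d)}{\eta_\pm^j\,(1+|U|^2)}.$$
In the chart $1/u$ one sees that these are $C^1$ sections. They are supported in $\overline{\mathbb B}_\pm$ and satisfy $|Z_j^\pm|\lesssim\omega^{-j}$. For a $C^1$ section $\varphi$, put
$$P_j^\pm=\int\big(E+L\varphi+\mathcal N(\varphi)\big)\overline{Z_j^\pm},$$
where the second-order term is integrated by parts once.

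**Proposition 3.5.** *Uniformly for $|\mathbf v|\le\delta$ and $\|\varphi\|_{\rm in}\le\lambda^{7/4}$,*
$$P_1^\pm=\frac{\pi\lambda_\mp}{d^2}-2\pi\mu^2\lambda_\pm\log\frac1\lambda+O(\lambda\log\Lambda),$$
$$P_2^\pm=-\frac{i\pi\lambda_\mp}{d^3}-\frac{\pi\varepsilon\,b_\pm(\xi_0)}{\overline{\lambda_\pm}}+O\Big(\frac{\lambda\log\Lambda}d\Big).$$

*Proof.* We work on $\mathbb B_+$, drop the index $+$ from $Z_j$ and $\eta$, and write $\chi_d=\chi(4\varrho/d)$. Direct computation gives
$$\sum_kD_kp_k=4D_\zeta p_{\bar\zeta},\qquad\sum_kD_kD_k+2|p|^2=4D_\zeta D_{\bar\zeta}+8|p_{\bar\zeta}|^2,\tag{3.15}$$
$$D_{\bar\zeta}Z_j=\frac{\partial_{\bar\zeta}\chi_d}{\eta^j(1+|U|^2)}-2\bar Up_{\bar\zeta}Z_j.\tag{3.16}$$
By Lemma 3.1, $|D_{\bar\zeta}Z_j|\preceq1/\omega$.

*Terms containing $\varphi$.* After integration by parts using (3.15), every term in $\int L\varphi\,\bar Z_j$ has an integrand $\preceq\omega^{-2}\|\varphi\|_{\rm in}$. This integral is therefore $\tilde O(\lambda^{7/4})$. By (3.10),
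$$\Big|\int\mathcal N(\varphi)\bar Z_j\Big|\preceq\lambda^{7/2}\int\omega^{-2-j}\preceq\lambda^{3/2}.$$
Both terms are negligible. It remains to treat the three parts of $E$.

*Tension field.* By (3.15) and (3.16),
$$\int\sum_kD_kp_k\,\bar Z_j=-4\int\frac{\partial_{\bar\zeta}U\,\partial_\zeta\chi_d}{\bar\eta^j(1+|U|^2)^2}+8\int U|p_{\bar\zeta}|^2\bar Z_j.$$
The last integral is $\tilde O(\lambda^2)$. On the support of $\nabla\chi_d$ we have $|U|\preceq\lambda$ and
$$\partial_{\bar\zeta}U=\lambda_-F(\bar\eta)+O(\lambda|\log d|),\qquad F(t)=-(t-2id)^{-2}.$$
In polar coordinates, $\int F(\bar\eta)\,\bar\eta^{-j}\,\partial_\zeta\chi_d=-\pi F^{(j-1)}(0)$. Since $F(0)=1/(4d^2)$ and $F'(0)=-i/(4d^3)$, we obtain the first term in each formula, with error $O(\lambda d^{1-j}|\log d|)$.

*Drift.* By (3.5) and Lemma 3.1, the term containing $b_-$ is $\tilde O(\lambda^2)$, and so is the term containing $b_+$ when $j=1$. For $j=2$, (3.7) gives
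$$p_\zeta\bar Z_2=-\frac{\lambda_+\chi_d}{(|\lambda_+|^2+\varrho^2)^2}\big(1+O(\varrho/d)\big).$$
The contribution of the drift is thus $-\pi\varepsilon b_+(\xi_0)/\overline{\lambda_+}+\tilde O(\lambda^2)$.

*Potential.* Replacing $V$ by $1$ costs $\tilde O(\lambda^2)$. We are left with
$$-\int\Phi(U)\,\chi_d\,\bar\eta^{-j},\qquad\Phi(U)=\Big(\frac{1-|U|^2}{1+|U|^2}+i\bar\kappa A\Big)\frac U{(1+|U|^2)^2}.$$
With $U_0$ in place of $U$, this equals $-2\pi\mu^2\lambda_+\log(d/\lambda)+O(\lambda)$ for $j=1$. For $j=2$ it vanishes, by integration in the angle.

To estimate the difference we use $|U-U_0|\lesssim\lambda/d$. For $\varrho<\lambda$ we have $|\Phi(U)-\Phi(U_0)|\lesssim(\varrho/\lambda)^4\lambda/d$. For $\varrho>\lambda$, (3.7) gives
$$\Phi(U)-\Phi(U_0)=\text{const}+O\Big(\frac{\lambda\varrho}{d^2}+\lambda\varrho|\log\varrho|+\frac{\lambda^3}{d\varrho^2}\Big).$$
The constant integrates to zero against $\chi_d\bar\eta^{-j}$ on $\{\varrho>\lambda\}$. The other terms contribute $O(\lambda d^{1-j})$. Since $|\log d|\lesssim\log\Lambda$, the proof is complete. ∎

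Define $\Psi\in\mathbb C^4=\mathbb R^8$ by
$$\Psi_1^\pm=\frac{P_1^\pm}{\pi\Lambda\lambda_\pm},\qquad\Psi_2^\pm=-\frac{\overline{\lambda_\pm}\,P_2^\pm}{\pi\varepsilon}.$$
By (3.3) and Proposition 3.5,
$$\Psi=\Psi^\infty(\mathbf v)+o(1)\quad\text{as }l\to\infty,\tag{3.17}$$
uniformly in $\mathbf v$ and $\varphi$, where
$$\Psi_1^{\infty,\pm}=e^{-2v_1\mp2\nu}-1-i\bar\kappa A,\qquad\Psi_2^{\infty,\pm}=b_\pm(\xi_0)+\frac{i\beta}2|\xi_*|\,e^{v_2\mp2i\operatorname{Im}\nu}.$$

**Lemma 3.6.** *$\Psi^\infty(0)=0$, and the differential $\mathbf M$ of $\Psi^\infty$ at $0$ is invertible.*

*Proof.* At $\mathbf v=0$ we have $b_\pm(\xi_0)=-i\beta|\xi_*|/2$, which gives the first assertion.

Let $\dot{\mathbf v}$ be in the kernel of $\mathbf M$. The first two equations read $2\dot v_1\pm2\dot\nu+(\beta+i\alpha)\dot A=0$. Since $\alpha>0$, they give $\dot\nu=0$ and $\dot A=\dot v_1=0$.

The last two equations then read $h+ik=0$ and $\bar h+i\bar k=0$, where
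$$h=e^{-i\arg\xi_*}DH(\xi_*)\dot\xi_0,\qquad k=\frac\beta2\Big(e^{-i\arg\xi_*}\dot\xi_0-|\xi_*|(\dot v_2+i\dot\gamma)\Big).$$
Thus $h=k=0$. As $DH(\xi_*)$ is invertible, $\dot\xi_0=0$. As $\beta>0$, we conclude that $\dot v_2=\dot\gamma=0$. ∎

### 3.5. Proof of Theorem 1.2

**Step 1: the coupled system.** Let $\chi_1=\chi(|\zeta|/R-2)$ and $\chi_2=1-\chi(|\zeta|/R)$. We look for a solution of (3.4) of the form
$$u=\Gamma(U)\varphi,\qquad\varphi=\chi_1\varphi_{\rm in}+\chi_2\psi.$$
Here $\varphi_{\rm in}$ is a section on $\mathbb D$, and $e^{il\theta}\psi$ is an equivariant function on $\mathbb R^N$. Consider the equations
$$L\varphi_{\rm in}=-E-\mathbf 1_{|\zeta|<2R}\,\mathcal N(\varphi)-[L,\chi_2]\psi+\sum c_j^\pm Y_j^\pm\quad\text{in }\mathbb D,\tag{3.18}$$
$$\varepsilon^2\bar\kappa\,\mathcal L(e^{il\theta}\psi)=-e^{il\theta}\big(\mathbf 1_{|\zeta|\ge2R}\,\mathcal N(\varphi)+[L,\chi_1]\varphi_{\rm in}\big)\quad\text{in }\mathbb R^N.\tag{3.19}$$
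The right-hand side of (3.18) is supported where $\chi_1=1$, and that of (3.19) where $\chi_2=1$. Multiply the equations by these cutoffs, use (3.11) and add. The result is
$$E+L\varphi+\mathcal N(\varphi)=\sum c_j^\pm Y_j^\pm.\tag{3.20}$$

Suppose that
$$\|\varphi_{\rm in}\|_{\rm in}\le\lambda^{7/4},\qquad\|e^{il\theta}\psi\|_{\rm out}\le e^{-R/3}.\tag{3.21}$$
By Lemma 3.1 and (3.10), the first three terms on the right of (3.18) have norm
$$\|\cdot\|_*\preceq\lambda^2+\lambda^{7/2}+e^{-R/12}\preceq\lambda^2.$$
In (3.19), the commutator is supported where $|\zeta|\ge3R$, so it is $O(e^{-R/2})$. The nonlinearity is cubic by (3.11), so it is $O(l^Ce^{-3R/4}\langle y\rangle^{-2})$.

Now solve (3.18) and (3.19) with these right-hand sides, using Proposition 3.3 and Lemma 3.4. The solutions satisfy
$$\|\varphi_{\rm in}^{\rm new}\|_{\rm in}\preceq\lambda^2,\qquad\|e^{il\theta}\psi^{\rm new}\|_{\rm out}\lesssim l^Ce^{-R/2}.$$
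For large $l$ they therefore satisfy (3.21) again. We also put
$$\mathbf v^{\rm new}=\mathbf v-\mathbf M^{-1}\Psi,$$
with $\Psi$ computed from $\mathbf v$ and $\varphi_{\rm in}$. By (3.17), $|\mathbf v^{\rm new}|\le C\delta^2+o(1)$. This is at most $\delta$ if we first fix $\delta$ small and then take $l$ large.

**Step 2: the fixed point.** Fix such an $l$. Let $\mathcal C$ be the set of triples $(\mathbf v,\phi,e^{il\theta}\psi)$ such that $|\mathbf v|\le\delta$, $\phi\in C^1(\overline{\mathbb D};\mathbb R^3)$, and $e^{il\theta}\psi$ is equivariant and satisfies the second bound in (3.21). This is a closed convex subset of
$$\mathbb R^8\times C^1(\overline{\mathbb D};\mathbb R^3)\times C^1_{\rm loc}(\mathbb R^N).$$
Given a triple, let $\varphi_{\rm in}$ be the part of $\phi$ tangent to the sphere at $U$, multiplied by the largest factor in $(0,1]$ for which (3.21) holds. Step 1 then defines a map from $\mathcal C$ to itself.

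The image is relatively compact, by the $W^{2,q}$ estimates. The map is also continuous. Indeed, along a convergent sequence in $\mathcal C$, the coefficients of $L$ converge, and the right-hand sides converge boundedly almost everywhere. Continuity then follows from compactness and uniqueness for (3.18), and from dominated convergence for (3.19).

The Schauder–Tychonoff theorem gives a fixed point. There $\phi$ is tangent and satisfies (3.21), so $\varphi_{\rm in}=\phi$ and (3.20) holds. Moreover $\Psi=0$, which means that
$$\sum_jc_j^\pm\int Y_j^\pm\,\overline{Z_k^\pm}=0,\qquad k=1,2.$$
By (3.7), the matrix $\big(|\lambda_\pm|^{j+k-2}\int Y_j^\pm\overline{Z_k^\pm}\big)_{j,k}$ converges to a positive diagonal matrix as $l\to\infty$. Hence all the $c_j^\pm$ vanish.

Thus $W=e^{il\theta}u$ defines a solution $f\in W^{2,q}_{\rm loc}(\mathbb R^N;\mathbb S^2)$ of (1.2), which is smooth by elliptic regularity. It equals $e_3$ on $\{r=0\}$ and is close to $-e_3$ at the poles of $U$, so it is not constant. Finally, (3.17) and Lemma 3.6 show that $\mathbf v\to0$ as $l\to\infty$.

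**Step 3: proof of (i) and (ii).** For large $|y|$ we have $|W|\le e^{-R/3}$ and $|\nabla W|\le|y|^{-1}$. The function
$$w(x,t)=(-t)^{-ia}W(x/\sqrt{-t})$$
solves $\partial_tw=\kappa\tau(w)$. On any annulus in $\mathbb R^N\setminus\{0\}$, both $w$ and $\nabla w$ are bounded for $t$ near $0^-$. Interior estimates for $\partial_t-\kappa\Delta$ bound all derivatives of $w$ on smaller annuli, up to $t=0$. This gives (ii) and, by scaling, (i).

**Step 4: proof of (iii).** In the tube over $\mathbb D$,
$$\frac{\varepsilon^2}2|\nabla f|^2=\frac{2|q|^2}{(1+|\varphi|^2)^2}+\frac{2V|u|^2}{(1+|u|^2)^2}.$$
By (3.7), (3.21) and Lemma 3.1, the integral of the right-hand side over $\mathbb D$ equals $\int_{\mathbb D}2|p|^2+o(1)=8\pi+o(1)$. Outside the tube $\|\nabla f\|_\infty\to0$, and the tube shrinks to $\Sigma$. This proves the convergence of the measures.

To find $a$, take the scalar product of (1.2) with $e_3\times f$. With $j_k=\partial_kf\cdot(e_3\times f)$, and $f^{(3)}$ the third component of $f$, we obtain
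$$\operatorname{div}j=\frac\alpha2\,y\cdot j+\alpha a\big(1-(f^{(3)})^2\big)+\frac\beta2\,y\cdot\nabla f^{(3)}.$$
Put $n=1-f^{(3)}$ and integrate against $G=e^{-\alpha|y|^2/4}$. The terms containing $j$ cancel, and
$$\alpha a\int(2n-n^2)\,G=-\frac\beta2\int n\Big(N-\frac\alpha2|y|^2\Big)G.\tag{3.22}$$
On $\mathbb D$ we have $\sqrt{n/2}=|U|(1+|U|^2)^{-1/2}+O(\lambda^{7/4})$. Hence
$$\int_{\mathbb D}n\gtrsim\lambda^2\Lambda,\qquad\int_{\mathbb D}n^2\lesssim\lambda^2.$$
Outside the tube, $n\lesssim e^{-2R/3}$. Since $N-\frac\alpha2|y|^2=2$ on $\Sigma$, identity (3.22) yields $2\alpha a\to-\beta$. ∎

## 4. Blow-up from data of finite energy. Theorem 1.3

In this section $l$ is fixed, and constants may depend on it. We use the variables $s=-\log(1-t)$ and $y=x/\sqrt{1-t}$, and we write $m=\mathcal R_{as}u(y,s)$. Then (LLG) becomes
$$\big(\partial_s+\tfrac12y\cdot\nabla+ia\big)u=\kappa\tau(u).\tag{4.1}$$

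### 4.1. The equation for the perturbation

There is a smooth map $g:\mathbb R^N\to SO(3)$ such that $ge_3=f$, and $g=\Gamma(W)$ for large $|y|$. Indeed, a lift $g_1$ of $f$ exists because $\mathbb R^N$ is contractible. The exterior of a large ball is simply connected, so there $\Gamma(W)=g_1\mathcal R_\vartheta$ for a smooth real function $\vartheta$. We cut off $\vartheta$ and take $g=g_1\mathcal R_\vartheta$.

For large $M$, define
$$g_M(y,s)=\begin{cases}g(y),&|y|\le Me^{s/2},\\ \Gamma\big(\chi(e^{-s/2}|y|/M)\,W(y)\big),&|y|>Me^{s/2}.\end{cases}$$
We write $u=g_M\phi$, where rotations act on $\phi\in\mathbb C$ as Möbius maps.

Formula (3.2) remains valid for this frame, with $p_k+\Omega_k\phi+\bar p_k\phi^2$ the vector field defined by $\Theta_k=g_M^{-1}\partial_kg_M$. To see this, note that locally $g_M$ differs from some $\Gamma(U)$ by a constant rotation on the left and a variable rotation about $e_3$ on the right.

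Let $\mathsf R$ be the matrix of $e_3\times$, and put
$$\Theta_0=g_M^{-1}\big(\partial_s+\tfrac12y\cdot\nabla\big)g_M+a\big(g_M^{-1}\mathsf Rg_M-\mathsf R\big).$$
Then (4.1) takes the form
$$\partial_s\phi=\mathcal L\phi+F_M(\phi).\tag{4.2}$$
Each term of $F_M$ is a fixed smooth function of $\phi$, multiplied either by a quadratic monomial in the components of $(\nabla\phi,\Theta_1,\dots,\Theta_N)$, or by a component of $\Theta_0$ or of some $\partial_k\Theta_k$.

Uniformly in $M$ and $s$, we have
$$|\Theta_k|\lesssim\langle y\rangle^{-1},\qquad|\nabla\Theta_k|+|\Theta_0|\lesssim\langle y\rangle^{-2}.\tag{4.3}$$
Only the bound for $\Theta_0$ needs comment. We have $\Gamma(e^{i\vartheta}w)=\mathcal R_\vartheta\Gamma(w)\mathcal R_{-\vartheta}$, and the cutoff is annihilated by $\partial_s+\frac12y\cdot\nabla$. For large $|y|$ this gives $|\Theta_0|\lesssim|\frac12y\cdot\nabla W+iaW|$. The last quantity is $O(|y|^{-2})$, by (3.1) and Theorem 1.2(i).

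Let $F_\infty$ be the nonlinearity obtained with $g$ in place of $g_M$. It does not depend on $s$, and $F_\infty(0)=0$. Its linear part $B$ satisfies
$$|B\phi|\lesssim\langle y\rangle^{-2}|\phi|+\langle y\rangle^{-1}|\nabla\phi|.$$

### 4.2. The linearized flow

Let $C_0$ denote the continuous functions vanishing at infinity. Consider the real Banach space
$$\mathcal X=\{\phi\in C^1(\mathbb R^N;\mathbb C):\nabla\phi\in C_0\},\qquad\|\phi\|_{\mathcal X}=|\phi(0)|+\|\nabla\phi\|_\infty.$$
Its elements are $o(|y|)$ at infinity, so $C_c^\infty$ is dense in $\mathcal X$. We also have $|B\phi|\lesssim\langle y\rangle^{-1}\|\phi\|_{\mathcal X}$. For $\varsigma>0$ and functions of $s\ge0$, set
$$\|h\|_{\mathcal Y}=\sup_se^{\varsigma s}\|h(s)\|_\infty,\qquad\|\phi\|_{\mathcal Z}=\sup_s\big(e^{\varsigma s}\|\phi(s)\|_{\mathcal X}+\|\phi(s)\|_\infty\big).$$

**Lemma 4.1.** *There are $\varsigma\in(\frac14,\frac12)$ and a finite-dimensional real subspace $\mathcal F\subset C_c^\infty$ with the following property. Let $\phi_0\in C_c^\infty$, and let $h\in C([0,\infty);C_0)$ with $\|h\|_{\mathcal Y}<\infty$. Then the equation $\partial_s\phi=(\mathcal L+B)\phi+h$ has a mild solution $\phi\in C([0,\infty);\mathcal X)$, depending linearly on $(\phi_0,h)$, such that*
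$$\phi(0)\in\phi_0+\mathcal F,\qquad\|\phi\|_{\mathcal Z}\lesssim\|\phi_0\|_{C^1}+\|h\|_{\mathcal Y}.$$

*Proof.* The semigroup $S(s)$ in (3.14) is strongly continuous on $\mathcal X$ and uniformly bounded on $L^\infty$. For $0<s\le1$ it maps $C_0$ to $\mathcal X$ with norm $O(s^{-1/2})$. The equation
$$\mathcal T(s)=S(s)+\int_0^sS(s-s')B\,\mathcal T(s')\,ds'$$
therefore defines a semigroup on $\mathcal X$.

For fixed $s$, the integral is a compact operator. Indeed, it sends the unit ball to bounded functions whose gradients are uniformly $O(\langle y\rangle^{-1})$ and bounded in $C^{0,1/2}$. On the other hand, $\|\nabla S(s)\phi\|_\infty\lesssim e^{-s/2}\|\nabla\phi\|_\infty$. So $S(s)$ is the sum of an operator of finite rank and one of norm $O(e^{-s/2})$. It follows that the essential spectral radius of $\mathcal T:=\mathcal T(1)$ is at most $e^{-1/2}$.

Choose $\varsigma\in(\frac14,\frac12)$ such that the circle of radius $e^{-\varsigma}$ does not meet the spectrum of the complexification of $\mathcal T$. Let $P$ be the spectral projection for the part outside this circle. It is real and has finite rank. For some $\delta_1>0$ and all $n\ge0$,
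$$\|\mathcal T^n(1-P)\|\lesssim e^{-(\varsigma+\delta_1)n},\qquad\|\mathcal T^{-n}P\|\lesssim e^{(\varsigma-\delta_1)n}.$$
By density, there is $\mathcal F\subset C_c^\infty$ that $P$ maps isomorphically onto its range.

A mild solution satisfies $\phi(n+1)=\mathcal T\phi(n)+k_n$, where $k_n$ depends linearly on $h$ and $\|k_n\|_{\mathcal X}\lesssim e^{-\varsigma n}\|h\|_{\mathcal Y}$. Choose $\phi(0)\in\phi_0+\mathcal F$ so that
$$P\phi(0)=-\sum_{n\ge0}\mathcal T^{-n-1}Pk_n.$$
Summing geometric series gives the required bound for $e^{\varsigma s}\|\phi(s)\|_{\mathcal X}$ at integer times, and hence at all times. The $L^\infty$ bound then follows from
$$\phi(s)=S(s)\phi(0)+\int_0^sS(s-s')(B\phi+h)(s')\,ds'.\qquad∎$$

### 4.3. Proof of Theorem 1.3

Put $\mathcal N_M=F_M-B$. The function $\mathcal N_M(0)$ is supported in $|y|\ge Me^{s/2}$, so (4.3) gives $\|\mathcal N_M(0)\|_{\mathcal Y}\lesssim M^{-2}$. If $\|\phi\|_{\mathcal Z},\|\tilde\phi\|_{\mathcal Z}\le\delta_0\le1$, then
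$$\|\mathcal N_M(\phi)-\mathcal N_M(\tilde\phi)\|_{\mathcal Y}\lesssim(\delta_0+M^{-1})\,\|\phi-\tilde\phi\|_{\mathcal Z}.\tag{4.4}$$
To check this, note first that the terms quadratic in $\nabla\phi$ obey (4.4) everywhere. For $|y|\le Me^{s/2}$ we have $F_M=F_\infty$. The other terms of $\mathcal N_M$ are then at least quadratic in $(\phi/\langle y\rangle,\nabla\phi)$, and both of these quantities are $O(\|\phi\|_{\mathcal X})$. For $|y|>Me^{s/2}$, each of the other terms of $F_M$ and of $B$ carries a factor $\langle y\rangle^{-1}\le M^{-1}e^{-s/2}$.

Take $\delta_0$ small, then $M$ large and $\phi_0$ small in $C^1$, for instance $\phi_0=0$. Lemma 4.1 and the contraction principle give a solution of (4.2) with $\|\phi\|_{\mathcal Z}\le\delta_0$ and $\phi(0)\in C_c^\infty$. By parabolic regularity, the corresponding $m$ is smooth, with bounded derivatives on $\mathbb R^N\times[0,t_0]$ for every $t_0<1$.

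*Proof of (i).* We have $m(\cdot,0)=e_3$ outside a ball, since there $g_M(\cdot,0)$ is the identity and $\phi(0)=0$. With $G=e^{-\epsilon\langle x\rangle}$, the identity $\partial_tm\cdot\Delta m=\alpha|\partial_tm|^2$ gives
$$\frac d{dt}\,\frac12\int|\nabla m|^2G=-\alpha\int|\partial_tm|^2G-\int\partial_tm\cdot(\nabla G\cdot\nabla m)\le\frac{\epsilon^2}{4\alpha}\int|\nabla m|^2G.$$
Apply Gronwall's lemma and let $\epsilon\to0$.

*Proof of (ii).* The convergence to $f$ holds because $\phi(s)\to0$ in $C^1_{\rm loc}$. By (3.2), $\sqrt{1-t}\,|\nabla m|=2|q|/(1+|\phi|^2)$. Using (4.3) and the bound on $\phi$, we obtain, uniformly in $x$,
$$\sqrt{1-t}\,|\nabla m(x,t)|=|\nabla f(y)|+O\big((1-t)^\varsigma\big).\tag{4.5}$$
This gives the rate.

*Proof of (iii).* Fix $\rho>0$. For $|x|\ge\rho/2$ and $t$ near $1$, the stereographic coordinate $w$ of $m$ satisfies $|w|\le1$. By (4.5) it also satisfies $|\nabla w|\lesssim(1-t)^{\varsigma-1/2}$. Hence $\tilde w=(1-\chi(2|x|/\rho))\,w$ obeys
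$$|(\partial_t-\kappa\Delta)\tilde w|\lesssim(1-t)^{2\varsigma-1}.$$
Since $\varsigma>1/4$, the integrals $\int_0^t(t-t')^{-1/2}(1-t')^{2\varsigma-1}dt'$ are bounded uniformly for $t<1$. Duhamel's formula shows that $\nabla\tilde w$ is bounded. ∎

**Remark 4.2.** The proof applies to every $\phi_0\in C_c^\infty$ that is small in $C^1$, with no symmetry assumption. For each such $\phi_0$ it gives $\phi_1$ in the fixed finite-dimensional space $\mathcal F$, depending on $\phi_0$ in a Lipschitz way, such that the initial datum $g_M(\cdot,0)(\phi_0+\phi_1)$ satisfies all the conclusions of Theorem 1.3.

## References

[1] J. Angerer, S. Kistner, B. Schörkhuber, *Existence of a stable shrinker for the corotational harmonic map heat flow in higher space dimensions*, arXiv:2607.27072.

[2] A. Bernand-Mantel, C. B. Muratov, T. M. Simon, *A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree ±1 harmonic maps from $\mathbb R^2$ to $\mathbb S^2$*, Arch. Ration. Mech. Anal. 239 (2021).

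[3] P. Biernat, R. Donninger, B. Schörkhuber, *Stable self-similar blowup in the supercritical heat flow of harmonic maps*, arXiv:1610.09497.

[4] C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, Mem. Amer. Math. Soc. 260 (2019).

[5] N. R. Cooper, *Solitary waves of planar ferromagnets and the breakdown of the spin-polarized quantum Hall effect*, Phys. Rev. Lett. 80 (1998).

[6] J. Dávila, M. del Pino, C. Pesce, J. Wei, *Blow-up for the 3-dimensional axially symmetric harmonic map flow into $S^2$*, arXiv:1902.03995.

[7] J. Dávila, M. del Pino, J. Wei, *Singularity formation for the two-dimensional harmonic map flow into $S^2$*, Invent. Math. 219 (2020).

[8] S. Ding, C. Wang, *Finite time singularity of the Landau–Lifshitz–Gilbert equation*, Int. Math. Res. Not. (2007), rnm012.

[9] H. Fan, *Existence of the self-similar solutions in the heat flow of harmonic maps*, Sci. China Ser. A 42 (1999).

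[10] A. Gastel, *Singularities of first kind in the harmonic map and Yang–Mills heat flows*, Math. Z. 242 (2002).

[11] S. Gustafson, K. Kang, T.-P. Tsai, *Schrödinger flow near harmonic maps*, Comm. Pure Appl. Math. 60 (2007).

[12] S. Gutiérrez, A. de Laire, *The Cauchy problem for the Landau–Lifshitz–Gilbert equation in BMO and self-similar solutions*, Nonlinearity 32 (2019).

[13] S. Gutiérrez, A. de Laire, *Self-similar shrinkers of the one-dimensional Landau–Lifshitz–Gilbert equation*, arXiv:2002.06858.

[14] J. Jendrej, J. Xu, X. Yuan, L. Zhao, *Quantized slow blowup dynamics for the energy-critical Schrödinger map flow*, arXiv:2610.20313.

[15] F. Lin, C. Wang, *Harmonic and quasi-harmonic spheres*, Comm. Anal. Geom. 7 (1999).

[16] F. Lin, J. Wei, *Traveling wave solutions of the Schrödinger map equation*, Comm. Pure Appl. Math. 63 (2010).

[17] F. Merle, P. Raphaël, I. Rodnianski, *Blowup dynamics for smooth data equivariant solutions to the critical Schrödinger map problem*, Invent. Math. 193 (2013).

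[18] B. Pineau, V. Vicol, *On rotated backwards self-similar solutions of the incompressible 3D Navier–Stokes equations*, arXiv:2607.09619.

[19] P. Plecháč, V. Šverák, *On self-similar singular solutions of the complex Ginzburg–Landau equation*, Comm. Pure Appl. Math. 54 (2001).

[20] J. Wei, Q. Zhang, Y. Zhou, *Finite-time singularity formations for the Landau–Lifshitz–Gilbert equation in dimension two*, arXiv:2210.05800.

[21] J. Xu, L. Zhao, *Blowup dynamics for smooth equivariant solutions to energy critical Landau–Lifschitz flow*, arXiv:2012.13879.
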